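\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Fluc}{\operatorname{Fluc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\Large\bfseries The Optimal Rate of Imry--Ma Rounding\\
for Two-Dimensional Disordered Spin Systems}
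\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal rate in the Aizenman--Wehr theorem on the
rounding of first-order phase transitions in two dimensions. Take a
classical or quantum spin system with interaction strength $J$ and a
random field of strength $\eps$. With high probability, boundary
conditions on an $L\times L$ box change the spatial average of the
observable coupled to the field by at most $CJ/(\eps(\log L)^{3/4})$.
The bound holds at every temperature. It requires no monotonicity,
symmetry, or translation invariance, and the field need not be Gaussian.
The previous general bound, due to Dario, Harel and Peled, has order
$(\log\log L)^{-1/4}$. A single nearest-neighbor system attains our
bound, up to a constant, at all large $L$.

It follows that the correlation length of the low-temperature
random-field Potts model, measured at a typical vertex, is
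$\exp(\Theta(\eps^{-4/3}))$, the scaling predicted by Ding and Wirth.
The proof uses local bounds that are uniform over exterior values and,
for anisotropic couplings, balanced directional perimeters from Zhang's
analysis of total variation denoising. It combines them with a perturbation
that plants a multiscale interface in the field without changing the
law of the field.
\end{abstract}

\section{Introduction}

Quenched disorder removes first-order phase transitions in two
dimensions. Imry and Ma~\cite{IM} predicted this effect. Aizenman and
Wehr~\cite{AW} proved it by showing that an observable coupled to a
random field has the same density in all Gibbs states. Their theorem
concerns infinite volume, and it does not say how large a box must be
before the effect is visible. We determine this size for general spin
systems.

Consider the formal Hamiltonian
\begin{equation}\label{eq:H}
 \mathcal H(\sigma)=\sum_{X}\Phi_X(\sigma)
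 -\sum_{v\in\Z^2}\sum_{i=1}^n h_{v,i}f_{v,i}(\sigma).
\end{equation}
The interaction $\Phi_X$ depends on the spins in a finite set
$X\subset\Z^2$. The observable $f_{v,i}$ depends on the spins near $v$
and satisfies $|f_{v,i}|\le1$. The fields $h_{v,i}$ are independent.
For a square $\Lambda$ of side $L$, write
$\langle\cdot\rangle^\tau_\Lambda$ for the Gibbs average with boundary
condition $\tau$. For a fixed index $i$, the quantity of interest is
\begin{equation}\label{eq:fluc}
 \Fluc(\Lambda)=\sup_{\tau,\tau'}\frac1{L^2}
 \Bigl|\sum_{v\in\Lambda}\bigl(\langle f_{v,i}\rangle_\Lambda^{\tau}
 -\langle f_{v,i}\rangle_\Lambda^{\tau'}\bigr)\Bigr|.
\end{equation}
The supremum is taken after the field has been sampled.

\subsection{Main results}

We begin with two informal statements for Gaussian fields of variance
$\eps^2$. Here $J$ bounds the energy per unit length of the terms that
cross a cut, and $n\eps^2\le J^2$. The letters $c,C$ denote positive
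constants, which are universal unless a dependence is indicated.

\begin{theorem}[Informal: the optimal rounding rate]\label{thm:inf1}
At every temperature, in mean square and with high probability,
\begin{equation}\label{eq:informal}
 \Fluc(\Lambda)\le\frac{CJ}{\eps(\log L)^{3/4}}.
\end{equation}
There is a nearest-neighbor system with two spin values for which the
reverse inequality holds in expectation at low temperature, with a
smaller constant, whenever $(\log L)^{3/4}\ge J/\eps$.
\end{theorem}

\begin{theorem}[Informal: the random-field Potts model]\label{thm:inf2}
Fix $q\ge2$ and a sufficiently low temperature, possibly zero. In the
$q$-state random-field Potts model, a monochromatic boundary condition
stops biasing the color of a typical vertex at side length
$\exp(\Theta((J/\eps)^{4/3}))$. The upper bound holds at all temperatures.
\end{theorem}

The formal versions are Theorems~\ref{thm:boundary} and~\ref{thm:sharp}
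and Corollary~\ref{cor:potts}. They allow different strengths $J_1,J_2$
in the two lattice directions, in which case $J=\sqrt{J_1J_2}$.
Table~\ref{tab} compares~\eqref{eq:informal} with the earlier bound.

\begin{table}[ht]
\centering
\caption{Bounds for general two-dimensional systems at fixed $J/\eps$.}
\label{tab}
\smallskip
\begin{tabular}{@{}lcc@{}}
\toprule
 & Dario--Harel--Peled~\cite{DHP} & This paper\\
\midrule
Bound on $\Fluc(\Lambda)$ & $(\log\log L)^{-1/4}$ & $(\log L)^{-3/4}$, optimal\\
Side length giving accuracy $\delta$ & $\exp\exp(C\delta^{-4})$ & $\exp(C\delta^{-4/3})$\\
Disorder & Gaussian & finite variance and Fisher information\\
Spins & classical & classical or quantum\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Related work}

\paragraph{General systems.}
Aizenman, Greenblatt and Lebowitz~\cite{AGL} extend the qualitative
theorem of~\cite{AW} to quantum systems. Ayuso Ventura, Chiarini,
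Helmuth and Powell~\cite{ACHP} treat the hard-core model. Dario, Harel
and Peled~\cite{DHP} give a quantitative bound on~\eqref{eq:fluc} for a
class that includes the random-field Potts and Edwards--Anderson models.
To our knowledge, theirs is the best previous bound without
monotonicity, and the optimal rate has remained open.

\paragraph{Monotone systems.}
For the random-field Ising model, Chatterjee~\cite{Ch} proves a doubly
logarithmic bound, and Aizenman and Peled~\cite{AP} prove a power law.
Ding and Xia~\cite{DX} and Aizenman, Harel and Peled~\cite{AHP} prove
exponential decay. Ding and Wirth~\cite{DW} show that, at zero
temperature, the boundary influence falls below a fixed threshold at
side length $\exp(\Theta(\eps^{-4/3}))$. Their upper bound holds at all
temperatures, and Ding and Zhuang~\cite{DZ} extend their lower bound to
low temperatures. At the end of their introduction, Ding and Wirth
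predict the same scaling for the random-field Potts model. They single
out the upper bound as the difficulty, because their proof depends on
monotonicity. The recent preprint~\cite{RB} concerns the rounding length
of the random-bond Potts model, which has a monotone random-cluster
representation. We claim no priority for that model.

\paragraph{Noise against perimeter.}
The exponent $3/4$ goes back to the matching theorems of Shor~\cite{Shor}
and Leighton and Shor~\cite{LS}; see Talagrand~\cite{Tal}. It also
describes the largest ratio of Gaussian mass to perimeter in a planar
box~\cite{DW,COP}. In a study of total variation denoising,
Zhang~\cite{Zhang} shows that the same order holds when the perimeter is
replaced by the geometric mean of its two directional parts.

\subsection{Contributions and proof ideas}

We prove local estimates
that hold for all exterior values at once, and then apply them to
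restrictions of a global optimizer; a similar step appears
in~\cite{Zhang}. We use this to control a Gibbs state
on small regions by the theorem itself at a smaller scale. To allow
$J_1\ne J_2$, we follow~\cite{Zhang} and
keep the two directional perimeters separate, balancing them by
stretching the lattice. This adjusts the shape of our regions and
produces the factor $\sqrt{J_1J_2}$.

We also use the familiar curve obtained by adding thin triangles at $K$
successive scales~\cite{Shor,Tal,DW}. Traditionally the direction of each
triangle is read from the field; in~\cite{DW} it is read from a small
core inside the triangle. The curve is then correlated with the Gibbs
states, and~\cite{DW} handles this correlation by monotonicity.

Our new step reverses the order. We first draw the curve from independent
coin tosses and glue two nearly optimal states along it. We then raise or
lower the field on each core, according to its coin, by a Metropolis
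move~\cite{Met}. The modified field has exactly the original law, so the
expected free energy does not change. Suppose that the densities of the
two states differ by $a$. For moves of $\rho$ standard deviations, the
glued state gains about $\rho\eps aK^{3/4}$ per unit length of the curve,
while gluing costs about $J$. Rejected moves contribute an error
quadratic in $\rho$, and the local estimates control its coefficient.
For a small fixed $\rho$, the resulting recursion over scales is a
contraction, and it gives $a\le CJ/(\eps K^{3/4})$.

\subsection{Outline}

Section~\ref{sec:setup} gives the hypotheses and the restriction lemma.
Section~\ref{sec:main} states the free-energy estimate.
Section~\ref{sec:boundary} deduces the boundary bounds and states their
sharpness. Sections~\ref{sec:comparison} and~\ref{sec:discussion} compare
the results with earlier work and describe their limits. The proofs are
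in Appendices~\ref{app:tools}--\ref{app:lower}.

\section{Local free energies and directional perimeters}\label{sec:setup}

\subsection{Directional perimeters}

For a finite set $A\subset\Z^2$, let $P_1(A)$ and $P_2(A)$ be the numbers
of horizontal and vertical edges with exactly one endpoint in $A$. Fix
$J_1\ge J_2>0$ and $0<\eps\le\sqrt{J_1J_2}$, and put
\[
 \cP(A)=J_1P_1(A)+J_2P_2(A),\quad J=\sqrt{J_1J_2},\quad
 b=\lceil J_1/J_2\rceil,\quad t_0=\min\{\eps,J_2\}.
\]
The integer $b$ is the stretching factor. These definitions give
\begin{equation}\label{eq:param}
 J\le J_2\sqrt b\le\sqrt2\,J,\qquad J_2/t_0\le J/\eps.
\end{equation}
The lower bounds use the following result~\cite[Theorem~2.2]{Zhang}.
If $g$ has independent $N(0,1)$ entries on a square $\Lambda$ of side
$L\ge4$, then
\begin{equation}\label{eq:D}
 \cD(g):=\max_{\varnothing\ne A\subseteq\Lambda}
 \frac{|\sum_{v\in A}g_v|}{\sqrt{P_1(A)P_2(A)}}
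 \quad\text{satisfies}\quad \E\cD(g)\le C(\log L)^{3/4}.
\end{equation}

\subsection{Hypotheses}

Fields are real arrays indexed by $\Z^2\times\{1,\dots,n\}$. Write
$\ip{m}{u}_B=\sum_{v\in B}\sum_i m_{v,i}u_{v,i}$. A \emph{weight} is a
deterministic array $\varphi$ with $\sum_i|\varphi_{v,i}|\le1$ for every
$v$. We are given a random field $h$ and a deterministic function $F_B$
for each finite $B\subset\Z^2$, with $F_\varnothing=0$. We assume the
following.

\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item The function $F_B$ depends only on the coordinates in $B$. It is
convex, and it is $1$-Lipschitz in each coordinate.
\item For each finite $A$ there is a measurable $W_A=W_A(h)\ge0$ with
$\norm{W_A}_{L^2}\le\cP(A)$ such that
\[
 |F_B(h')-F_A(h')-F_{B\setminus A}(h')|\le W_A
\]
for all finite $B\supseteq A$ and all $h'$ with $\norm{h'-h}_\infty\le\eps$.
\item The variables $h_{v,i}$ are independent, and
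$\sum_i\Var(h_{v,i})\le J^2$ for every $v$. Each has a density $p$ with
\[
 \int\bigl(\sqrt{p(x+s)}-\sqrt{p(x)}\bigr)^2dx\le\frac{s^2}{4\eps^2}
 \qquad(s\in\R).
\]
\end{enumerate}
The last inequality holds when the Fisher information
$4\int((\sqrt p)')^2$ is at most $\eps^{-2}$. In particular it holds for
Gaussian variables of variance $\eps^2$ and arbitrary means.

\paragraph{Spin systems.}
In~\eqref{eq:H}, let $f_{v,i}$ be supported on a set $S_v\ni v$ of
bounded diameter. Let $\mathcal H_B$ be the sum of the terms supported in
$B$, and set
\[
 F_B=\beta^{-1}\log\int e^{-\beta\mathcal H_B},
\]
with a product probability measure on the spins in $B$. At
$\beta=\infty$, set $F_B=\sup(-\mathcal H_B)$. Then (H1) holds. Deleting
a term of the Hamiltonian changes the free energy by at most its supremum
norm. Hence the inequality in (H2) holds with
\[
 W_A=\sum_{X\text{ split}}\norm{\Phi_X}_\infty
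 +\sum_{v:\,S_v\text{ split}}\ \sum_i(|h_{v,i}|+\eps),
\]
where a set is split if it meets both $A$ and its complement.

For single-site observables and nearest-neighbor interactions bounded by
$J_1$ horizontally and $J_2$ vertically, this gives $W_A\le\cP(A)$. For
bounded finite-range interactions and fields with bounded second moments,
it gives (H2) with a finite constant $J_1=J_2$. The second case includes
random-bond models and the Edwards--Anderson spin glass.

For quantum spins with finite-dimensional state spaces, use the
normalized trace and the operator norm. The same conclusions follow
because $X\mapsto\log\operatorname{Tr}e^X$ is convex and $1$-Lipschitz
on Hermitian matrices.

\subsection{Exterior conditions and restriction}

Fix a realization of $h$. An \emph{exterior condition} on $\Lambda$ is a
function $G$ that satisfies (H1) for $\Lambda$ and obeys
$|G(h')-F_\Lambda(h')|\le W_\Lambda$ whenever
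$\norm{h'-h}_\infty\le\eps$. A \emph{profile} on $\Lambda$ is a
subgradient at $h$ of an exterior condition.

The free energy with a boundary condition $\tau$ is an exterior
condition. Thus $(\langle f_{v,i}\rangle^\tau_\Lambda)_{v\in\Lambda,\,i\le n}$
is a profile, even when $\tau$ depends on $h$. At zero temperature, the
values of the observables in any ground state form a profile. The
restriction of a classical or quantum Gibbs state on $B\supseteq\Lambda$
gives a profile through $G=F_B-F_{B\setminus\Lambda}$.

Call an array $m$ \emph{$\kappa$-admissible for $B$} if $|m_{v,i}|\le1$
on $B$ and
\begin{equation}\label{eq:adm}
 F_B(h+u)\ge F_B(h)+\ip{m}{u}_B-\kappa
 \qquad\text{whenever }\norm u_\infty\le\eps.
\end{equation}
The next lemma plays the role of~\cite[Lemma~2.1]{Zhang}.

\begin{lemma}[Restriction]\label{lem:restrict}
Let $\Lambda$ be finite.
\begin{enumerate}[label=(\alph*)]
\item Every profile on $\Lambda$ is $2W_\Lambda$-admissible for $\Lambda$.
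\item Let $\varphi$ be a weight, let $|t|\le\eps$, and let $m$ be a
subgradient of $F_\Lambda$ at $h+t\varphi$. Then $m$ is
$2|t||\Lambda|$-admissible for $\Lambda$, and it is
$(2|t||B|+2W_B)$-admissible for every $B\subseteq\Lambda$.
\end{enumerate}
\end{lemma}

See Appendix~\ref{app:tools} for the proof.

\section{Main free-energy results}\label{sec:main}

\subsection{The finite-volume estimate}

Fix a weight $\varphi$. For $t>0$, define two chord slopes and their
expected gap:
\[
 Y_B^\pm(t)=\pm\frac{F_B(h\pm t\varphi)-F_B(h)}t,\qquad
 \Gamma_B(t)=\E\bigl[Y_B^+(t)-Y_B^-(t)\bigr].
\]
By (H1), $\Gamma_B$ is nondecreasing and $0\le\Gamma_B\le2|B|$.

\begin{theorem}[Rounding of the free energy]\label{thm:main}
Assume (H1)--(H3). For every finite $\Lambda\subset\Z^2$, every weight
$\varphi$, and every $0<t\le t_0$,
\begin{equation}\label{eq:main}
 \Gamma_\Lambda(t)\le\frac{CJ}{\eps\,\{\log(et_0/t)\}^{3/4}}
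 \left(|\Lambda|+\frac{\cP(\Lambda)}t\right).
\end{equation}
\end{theorem}

Appendix~\ref{app:main} contains the proof.

\medskip\noindent\textbf{Interpretation of the bound.}
At a first-order transition, $\Gamma_\Lambda(t)/|\Lambda|$ would stay
positive as $\Lambda$ grows and then $t\downarrow0$. The theorem bounds
the jump that can be seen at resolution $t$. The logarithm counts the
length scales up to $t_0/t$. The second term in parentheses is a
boundary correction.

\subsection{The infinite-volume order parameter}

\begin{corollary}[Modulus of continuity]\label{cor:pressure}
Suppose that (H1)--(H3) hold for $h+a\varphi$ for every $a$ in an open
interval $I$. Suppose also that
$\psi(a)=\lim_{L\to\infty}L^{-2}\E F_{\{1,\dots,L\}^2}(h+a\varphi)$
exists for all real $a$, as it does for translation-invariant spin
systems and constant weights. Then $\psi$ is differentiable on $I$, and
\[
 |\psi'(a)-\psi'(a')|\le
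 \frac{CJ}{\eps\,\{\log(et_0/|a-a'|)\}^{3/4}}
 \qquad(a,a'\in I,\ 0<|a-a'|\le t_0).
\]
\end{corollary}

This is proved in Appendix~\ref{app:consequences}.

\section{Boundary influence and sharpness}\label{sec:boundary}

Throughout this section, put
\[
 r_L=\frac{J}{\eps(\log L)^{3/4}},\qquad L_0=\max\{4,b^2\}.
\]

\subsection{Upper bounds uniform over boundary conditions}

\begin{theorem}[Boundary influence]\label{thm:boundary}
Assume (H1)--(H3). Let $\Lambda$ be a square of side $L\ge L_0$, and let
$m^0$ be a measurable choice of subgradient of $F_\Lambda$ at $h$. For
each weight $\varphi$ there is a random variable $R$ with
\[
 \norm R_{L^2}\le Cr_L,\qquad \PP\{R>Cr_L\}\le L^{-1/3},
\]
such that every profile $m$ on $\Lambda$ satisfies
\begin{equation}\label{eq:boundary}
 L^{-2}\bigl|\ip m\varphi_\Lambda-\E\ip{m^0}\varphi_\Lambda\bigr|\le R.
\end{equation}
Moreover, if $m=m(h)$ is a measurable choice of profile, then for each $i$,
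\begin{equation}\label{eq:l1}
 L^{-2}\sum_{v\in\Lambda}\bigl|\E m_{v,i}-\E m^0_{v,i}\bigr|\le Cr_L.
\end{equation}
\end{theorem}

For a spin system, $m^0$ is the Gibbs average with free boundary
conditions. The weight $\varphi_{v,i'}=\one\{i'=i\}$ gives
$\Fluc(\Lambda)\le2R$, which is~\eqref{eq:informal}. The proof is in
Appendix~\ref{app:consequences}.

\subsection{Lower bounds and sharpness}

\begin{theorem}[Sharpness of the rate]\label{thm:sharp}
There are universal $c,\beta_0>0$ with the following property. For all
$J_1\ge J_2>0$ and $0<\eps\le J/\sqrt2$, there is a nearest-neighbor
system with two spin values, single-site observables, and independent
$N(0,\eps^2)$ fields that satisfies (H1)--(H3) and obeys
\[
 \E\Fluc\bigl(\{L+1,\dots,2L\}^2\bigr)\ge c\min\{1,r_L\}
\]
for all $L\ge4$ and all $\beta\in[\beta_0/J_2,\infty]$.
\end{theorem}

The system does not depend on $L$. Thus Theorem~\ref{thm:boundary} has
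the optimal dependence on $L$, $\eps$, $J_1$, and $J_2$. The observables
in this example vary slowly in space. The following example shows that
translation invariance does not improve the exponent.

\begin{remark}[A translation-invariant example]\label{rem:layers}
Take $\beta=\infty$, spins $\sigma_v=(\sigma_v^k)_{k\ge1}\in\{\pm1\}^{\mathbb N}$,
and one standard Gaussian field $g_v$ at each vertex. For neighbors
$u,v$, set
\[
 \Phi_{\{u,v\}}=\sum_kk^{-2}\one\{\sigma_u^k\ne\sigma_v^k\},\qquad
 f_v=\sum_kk^{-2}2^{-k}\sigma_v^k.
\]
The layers decouple. Starting from a constant configuration of layer $k$,
flipping a nonempty set $A\subseteq\Lambda$ raises the energy by at least
$k^{-2}\sqrt{P_1(A)P_2(A)}\,(2-2^{1-k}\cD(g))$. Let $k\ge1$ be the least
integer with $2^k>2\E\cD(g)$. With probability at least $1/2$, the ground
state of layer $k$ equals its boundary value for both constant boundary
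conditions. On that event, \eqref{eq:D} gives, for $L\ge16$,
\[
 \Fluc(\Lambda)\ge2k^{-2}2^{-k}\ge c(\log L)^{-3/4}(\log\log L)^{-2}.
\]
In particular, no power law in $L$ holds for general
translation-invariant systems.
\end{remark}

\subsection{The random-field Potts model}

Let $\sigma_v\in\{1,\dots,q\}$, and let $g_{v,i}$ be independent standard
Gaussian variables. With $e_1,e_2$ the coordinate vectors, the model is
\begin{equation}\label{eq:potts}
 \mathcal H(\sigma)=\sum_{k=1}^2J_k\sum_v\one\{\sigma_v\ne\sigma_{v+e_k}\}
 -\eps\sum_vg_{v,\sigma_v}.
\end{equation}
Let $\mu^1_\Lambda$ be its Gibbs measure on a square $\Lambda$ of side
$L$ with boundary color $1$. Define
\[
 \mathfrak m(L)=\frac1{L^2}\sum_{v\in\Lambda}
 \Bigl|\E\mu^1_\Lambda(\sigma_v=1)-\frac1q\Bigr|,\qquad
 \xi(\delta)=\min\{L\ge L_0:\mathfrak m(L)\le\delta\}.
\]

\begin{corollary}[Correlation length]\label{cor:potts}
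Let $q\ge2$, $0<\delta<1-1/q$, and $0<\eps\le J/\sqrt q$. At every
temperature,
\[
 \xi(\delta)\le\max\Bigl\{b^2,\ \exp\bigl(C(J/(\eps\delta))^{4/3}\bigr)\Bigr\}.
\]
There are $c,\beta_0>0$, depending only on $q$ and $\delta$, such that
for $\beta\in[\beta_0/J_2,\infty]$,
\[
 \xi(\delta)\ge\exp\bigl(c(J/\eps)^{4/3}\bigr).
\]
\end{corollary}

Theorem~\ref{thm:sharp} and Corollary~\ref{cor:potts} are proved in
Appendix~\ref{app:lower}.

\section{Comparison with existing results}\label{sec:comparison}

\paragraph{General quantitative rounding.}
The argument of~\cite{DHP} searches through many scales for boxes in
which a rare fluctuation of the field suppresses the boundary influence.
The number of scales needed is exponential in an inverse power of the
accuracy, which leads to a double logarithm. Our argument adds up typical
fluctuations from $K$ scales along one interface, and it pays for the
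interface only once.

\paragraph{The Ising correlation length.}
For $q=2$, monotonicity bounds the influence at the center of a square of
side $2L+1$ by the influence at any vertex of a square of side $L$.
Corollary~\ref{cor:potts} therefore recovers the upper bound
of~\cite{DW}. For $q\ge3$, the upper bound is the new part of the
corollary. Its lower bound adapts the Peierls argument of~\cite{DZ},
with~\eqref{eq:D} as input.

\section{Discussion}\label{sec:discussion}

Theorems~\ref{thm:boundary} and~\ref{thm:sharp} identify, up to a
constant, the worst-case boundary influence on spatial averages in
two-dimensional disordered systems. The scale $(\log L)^{3/4}$, which
measures Gaussian noise against directional perimeter in~\eqref{eq:D},
thus governs rounding without any ordering of the states.

All our bounds average over vertices. Ding and Wirth measure the
influence at the center of the box. For $q\ge3$, \eqref{eq:l1} controls
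that influence at most vertices, but it does not single out the center.
We also do not prove uniqueness of the Gibbs state, since two states can
have the same spatial averages. Discrete fields do not satisfy (H3).
Finally, particular models may decay much faster than the general rate,
as the Ising model does, and it would be interesting to prove this for
the Potts model.

\appendix

\section{Shared tools}\label{app:tools}

\subsection{Auxiliary lemmas}

\begin{lemma}[Gluing]\label{lem:glue}
Let $m^+$ and $m^-$ be $\kappa$-admissible for $\Lambda$, and let
$A\subseteq\Lambda$. The array equal to $m^+$ on $A$ and to $m^-$ on
$\Lambda\setminus A$ is $(2\kappa+4W_A)$-admissible for $\Lambda$.
\end{lemma}

\begin{lemma}[A local bound uniform over exterior values]\label{lem:local}
Let $B$ be finite and $0<s\le\eps$. There is a random variable $Z_B$ with
$\norm{Z_B}_{L^2}\le4J\sqrt{|B|}/s$ such that
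\[
 |\ip m\varphi_B-x|\le\Gamma_B(s)+Z_B+\kappa/s
\]
for all $x\in[\E Y_B^-(s),\E Y_B^+(s)]$, all $\kappa\ge0$, and all $m$
that are $\kappa$-admissible for $B$.
\end{lemma}

\subsection{Proofs of the restriction and auxiliary lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:restrict}]
For (a), replace $G$ by $F_\Lambda$ twice in the inequality
$G(h+u)\ge G(h)+\ip mu_\Lambda$.

For (b), put $\tilde h=h+t\varphi$ and fix $u$ with
$\norm u_\infty\le\eps$. Let $h^\circ$ equal $h+u$ on $B$ and $\tilde h$
elsewhere. Both fields are within $\eps$ of $h$. The subgradient
inequality and (H2) give
\[
 \ip m{u-t\varphi}_B\le F_\Lambda(h^\circ)-F_\Lambda(\tilde h)
 \le F_B(h+u)-F_B(\tilde h)+2W_B.
\]
The term $2W_B$ is not needed when $B=\Lambda$. By (H1), the entries of
$m$ lie in $[-1,1]$, and both $|\ip m{t\varphi}_B|$ and
$|F_B(\tilde h)-F_B(h)|$ are at most $|t||B|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
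Given $u$ with $\norm u_\infty\le\eps$, let $u^+=u\one_A$ and
$u^-=u\one_{\Lambda\setminus A}$. Four applications of (H2) give
\[
 F_\Lambda(h+u)+F_\Lambda(h)\ge F_\Lambda(h+u^+)+F_\Lambda(h+u^-)-4W_A.
\]
Now apply~\eqref{eq:adm} to the pairs $(m^+,u^+)$ and $(m^-,u^-)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Write $Y^\pm=Y_B^\pm(s)$. Taking $u=\pm s\varphi$ in~\eqref{eq:adm} gives
\[
 Y^--\kappa/s\le\ip m\varphi_B\le Y^++\kappa/s.
\]
The stated inequality follows with $Z_B=|Y^+-\E Y^+|+|Y^--\E Y^-|$.
For deterministic $u$, the Efron--Stein
inequality~\cite[Theorem~3.1]{BLM} and (H1) give
$\Var F_B(h+u)\le\sum_{v\in B}\sum_i\Var(h_{v,i})\le J^2|B|$. Hence each
$Y^\pm$ has standard deviation at most $2J\sqrt{|B|}/s$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

\subsection{Auxiliary lemmas}

\subsubsection{A random cut with cores at many scales}

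For an integer $K\ge1$, put
\[
 N=\lceil\sqrt K\rceil,\qquad H=8^{2K},\qquad d_j=8^{2K-j},\qquad
 \theta_j=\frac{d_j}{4H}\qquad(1\le j\le K).
\]

\begin{lemma}[Random cut]\label{lem:cut}
There are a filtration $\cG_0\subseteq\dots\subseteq\cG_K$, a random set
$A\subset\Z^2$, random families $\cT_1,\dots,\cT_K$ of finite subsets of
$\Z^2$, called cores, and a sign $z_T$ for each core, with the following
properties.
\begin{enumerate}[label=(\roman*)]
\item All cores are pairwise disjoint. A core $T$ lies in $A$ if $z_T=+1$
and in the complement of $A$ if $z_T=-1$.
\item The family $\cT_j$ is $\cG_{j-1}$-measurable. Its signs are
$\cG_j$-measurable, and they are independent and uniform given $\cG_{j-1}$.
\item Every $T\in\cT_j$ has $|T|=bNd_j^2$. Each vertex belongs to a core
of $\cT_j$ with probability $\theta_j$.
\item For every finite $\Lambda$,
\[
 \E\cP(A\cap\Lambda)\le\cP(\Lambda)+\frac{3J_2|\Lambda|}H,\qquad
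 \E\sum_{T\in\cT_j}\cP(T\cap\Lambda)\le\theta_j\cP(\Lambda)+\frac{3J_2|\Lambda|}H.
\]
\end{enumerate}
\end{lemma}

\subsubsection{A move that preserves the law of the field}

The next lemma records standard properties of the Metropolis rule.
The Hellinger estimate for small perturbations of product measures is
also standard; compare~\cite{Ch2}.

\begin{lemma}[Metropolis move]\label{lem:move}
Let $B$ be finite, let $p$ be the density of $h_B$, and let $u$ be a
deterministic array on $B$. Where $p(x)>0$, define
\[
 r^\pm(x)=\Bigl(1-\frac{p(x\pm u)}{p(x)}\Bigr)_+.
\]
Draw an independent uniform sign $z$. Replace $h_B$ by $h_B+zu$ with
probability $1-r^z(h_B)$, and otherwise leave it unchanged. The result
has density $p$. Moreover,
\[
 \E r^+(h_B)=\E r^-(h_B),\qquad
 \norm{r^\pm(h_B)}_{L^2}\le\norm u_2/\eps.
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main} by planting an interface}

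\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix the system and the weight. For $K\in\{1,4,16,\dots\}$, define
\[
 t_K=t_08^{-2K},\qquad V_K(B)=|B|+8^{2K}\frac{\cP(B)}{J_2},\qquad
 \omega_K=\sup_B\frac{\Gamma_B(t_K)}{V_K(B)},
\]
where the supremum is over nonempty finite sets. Then $\omega_K\le2$.
We will prove that, for $K\ge4$ and $0<\rho\le1$,
\begin{equation}\label{eq:rec}
 \omega_K\le\Bigl(\frac{256}\rho+4\rho\Bigr)\frac{J}{\eps K^{3/4}}
 +4\rho\,\omega_{K/4}.
\end{equation}
Fix such $K$ and $\rho$ and a nonempty finite set $\Lambda$. Abbreviate
$t=t_K$, $s=t_{K/4}$, and $V=V_K(\Lambda)$. Note that $t\le J_2/H$ and
$t\le s\le\eps$.

\medskip\noindent\emph{Step 1: Glue two states along an independent cut.}
Let $m^\pm$ be the subgradient of least Euclidean norm of $F_\Lambda$ at
$h\pm t\varphi$. These are measurable functions of $h$. By convexity,
\begin{equation}\label{eq:gap}
 \E\ip{m^+-m^-}\varphi_\Lambda\ge\Gamma_\Lambda(t).
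\end{equation}
Sample the objects of Lemma~\ref{lem:cut} independently of $h$. Let $m$
equal $m^+$ on $A\cap\Lambda$ and $m^-$ on $\Lambda\setminus A$. By
Lemmas~\ref{lem:restrict}(b) and~\ref{lem:glue}, $m$ is
$\kappa$-admissible for $\Lambda$ with
$\kappa=4t|\Lambda|+4W_{A\cap\Lambda}$. Since $A$ is independent of $h$,
(H2) and Lemma~\ref{lem:cut}(iv) give
\begin{equation}\label{eq:kappa}
 \E\kappa\le\frac{16J_2|\Lambda|}H+4\cP(\Lambda)\le\frac{16J_2V}H.
\end{equation}

\medskip\noindent\emph{Step 2: Plant the cut in the field.}
For $T\in\cT_j$, put
\[
 \lambda_j=\frac{\rho\eps}{\sqrt{|T|}}=\frac{\rho\eps}{d_j\sqrt{bN}}.
\]
On each nonempty set $B=T\cap\Lambda$, perform the move of
Lemma~\ref{lem:move} with $u=\lambda_j\varphi|_B$ and sign $z_T$. Use
fresh randomness to decide whether each move is accepted. Let $h^{(j)}$
be the field after the moves for $\cT_1,\dots,\cT_j$, with $h^{(0)}=h$.

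We claim that $h^{(j)}$ and $h^{(j-1)}$ have the same law. Condition on
$\cG_{j-1}$. This fixes the cores of $\cT_1,\dots,\cT_j$ and the signs of
the earlier families. The earlier moves read and change only coordinates
in the earlier cores. By disjointness, the restrictions of $h^{(j-1)}$ to
the sets $T\cap\Lambda$, $T\in\cT_j$, still have their original laws.
They are independent of each other and of the remaining coordinates.
The signs of $\cT_j$ are uniform and independent of each other and of
$h^{(j-1)}$. Lemma~\ref{lem:move} now shows that the moves for $\cT_j$
preserve the conditional law of the whole field. Averaging over
$\cG_{j-1}$ proves the claim.

Thus $h'=h^{(K)}$ has the law of $h$, and
$\E F_\Lambda(h')=\E F_\Lambda(h)$. These expectations are finite by (H1)
and (H3). Since $\norm{h'-h}_\infty\le\eps$, inequalities~\eqref{eq:adm}
and~\eqref{eq:kappa} yield
\begin{equation}\label{eq:upper}
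 \E\ip m{h'-h}_\Lambda\le\frac{16J_2V}H.
\end{equation}

\medskip\noindent\emph{Step 3: The gain on one core.}
Condition on $\cG_{j-1}$, and fix $T\in\cT_j$ with
$B=T\cap\Lambda\ne\varnothing$. The conditioning does not affect the law
of $h$. Put $X^\pm=\ip{m^\pm}\varphi_B$ and $r^\pm=r^\pm(h_B)$. By
Lemma~\ref{lem:cut}(i), $m=m^{z_T}$ on $B$, whatever the later signs are.
The sign $z_T$ is uniform and independent of $h$. Hence
\begin{equation}\label{eq:core}
 \E\bigl[\ip m{h'-h}_B\bigm|\cG_{j-1}\bigr]
 =\frac{\lambda_j}2\,\E_h\bigl[(1-r^+)X^+-(1-r^-)X^-\bigr],
\end{equation}
where $\E_h$ integrates over $h$ only. The $L^2$ norms in this step also
refer to $h$.

Let $x=\E_hY_B^-(s)$. Since $\E_hr^+=\E_hr^-$, the expectation on the
right of~\eqref{eq:core} equals
\[
 \E_h(X^+-X^-)-\E_h[r^+(X^+-x)]+\E_h[r^-(X^--x)].
\]
Lemmas~\ref{lem:restrict}(b) and~\ref{lem:local}, with the definition of
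$\omega_{K/4}$, give
\[
 \norm{X^\pm-x}_{L^2}\le\omega_{K/4}V_{K/4}(B)
 +\frac{4J\sqrt{|B|}+2t|B|+2\cP(B)}s.
\]
Lemma~\ref{lem:move} gives
$\norm{r^\pm}_{L^2}\le\rho\sqrt{|B|/|T|}\le\rho$. We use the first of
these bounds for the term containing $\sqrt{|B|}$, and the second for the
other terms. By~\eqref{eq:param}, $J/\sqrt{|T|}\le J_2/d_K$. Also
$t\le J_2/d_K$. The Cauchy--Schwarz inequality therefore shows
that~\eqref{eq:core} is at least
\begin{equation}\label{eq:gain}
 \frac{\lambda_j}2\bigl\{\E_h\ip{m^+-m^-}\varphi_B-2\rho\,\mathcal E(B)\bigr\},
\end{equation}
where
\[
 \mathcal E(B)=\omega_{K/4}V_{K/4}(B)+\frac{6J_2|B|/d_K+2\cP(B)}s.
\]

\medskip\noindent\emph{Step 4: Sum over cores and scales.}
The array $\E(m^+-m^-)$ is deterministic. Hence Lemma~\ref{lem:cut}(iii)
and~\eqref{eq:gap} give
\[
 \E\sum_{T\in\cT_j}\E_h\ip{m^+-m^-}\varphi_{T\cap\Lambda}
 =\theta_j\,\E\ip{m^+-m^-}\varphi_\Lambda\ge\theta_j\Gamma_\Lambda(t).
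\]
Parts (iii) and (iv) of that lemma also give
\[
 \E\sum_{T\in\cT_j}|T\cap\Lambda|\le\theta_jV,\qquad
 \E\sum_{T\in\cT_j}\cP(T\cap\Lambda)
 \le\theta_j\Bigl(\cP(\Lambda)+\frac{12J_2|\Lambda|}{d_j}\Bigr)
 \le\frac{12\theta_jJ_2V}{d_K}.
\]
Recall that $d_K=8^K$, $s=t_08^{-K/2}$, and
$V_{K/4}(B)=|B|+8^{K/2}\cP(B)/J_2$. Using~\eqref{eq:param} and $K\ge4$,
we obtain
\begin{align*}
 \E\sum_{T\in\cT_j}\mathcal E(T\cap\Lambda)
 &\le\theta_jV\Bigl\{\omega_{K/4}\bigl(1+12\cdot8^{-K/2}\bigr)
 +\frac{30J_2}{t_0}8^{-K/2}\Bigr\}\\
 &\le2\theta_jV\Bigl\{\omega_{K/4}+\frac J{\eps K^{3/4}}\Bigr\}.
\end{align*}
The product $\lambda_j\theta_j/2=\rho\eps/(8H\sqrt{bN})$ does not depend
on $j$. Summing~\eqref{eq:gain} over all cores and comparing
with~\eqref{eq:upper} gives
\[
 \frac{K\rho\eps}{8H\sqrt{bN}}
 \Bigl[\Gamma_\Lambda(t)-4\rho V\Bigl\{\omega_{K/4}+\frac J{\eps K^{3/4}}\Bigr\}\Bigr]
 \le\frac{16J_2V}H.
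\]
By~\eqref{eq:param} and $N\le2\sqrt K$, we have
$J_2\sqrt{bN}\le2JK^{1/4}$. Dividing by $V$ and taking the supremum over
$\Lambda$ proves~\eqref{eq:rec}.

\medskip\noindent\emph{Step 5: Solve the recursion.}
Take $\rho=1/24$ and put $y_K=\omega_K\eps K^{3/4}/J$. Since $4^{3/4}<3$,
\eqref{eq:rec} gives $y_K\le6145+y_{K/4}/2$. Also $y_1\le2$, because
$\eps\le J$. Thus $y_K\le12290$ for all $K\in\{1,4,16,\dots\}$.

Now let $0<t\le t_0/64$ be arbitrary, and choose the largest such $K$
with $t\le t_K$. Then $\log(et_0/t)\le18K$ and
$8^{2K}/J_2\le1/t_K\le1/t$. Therefore
\[
 \Gamma_\Lambda(t)\le\Gamma_\Lambda(t_K)
 \le\omega_K\bigl(|\Lambda|+\cP(\Lambda)/t\bigr),
\]
which gives~\eqref{eq:main}. For $t_0/64<t\le t_0$, the bound follows
from $\Gamma_\Lambda\le2|\Lambda|$ and $\eps\le J$.
\end{proof}

\subsection{Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
\emph{Construction in one strip.}
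We first work in $\R\times[-H/2,H/2)$. Put $\ell_j=4bNd_j$. The intervals
of stage $j$ are $I=[k\ell_j,(k+1)\ell_j)$, $k\in\Z$. Let $\chi_I$ be the
tent function that vanishes off $I$, equals one at the midpoint of $I$,
and is linear on each half. Attach independent uniform signs $z_I$ to the
intervals of all stages. Define
\[
 \gamma_0=0,\qquad
 \gamma_j=\gamma_{j-1}+d_j\sum_{I\text{ of stage }j}z_I\chi_I.
\]
For an integer $x$, the increment $\gamma_j(x+1)-\gamma_j(x)$ is a sum of
$j$ independent symmetric terms $\pm1/(2bN)$. Consequently,
\begin{equation}\label{eq:slope}
 \E|\gamma_j(x+1)-\gamma_j(x)|\le\frac{\sqrt K}{2bN}\le\frac1{2b}.
\end{equation}
Let $I^\circ=[(k+\frac14)\ell_j,(k+\frac34)\ell_j)$ be the middle half of
$I$. The core of $I$ is
\[
 \{(x,y):x\in I^\circ,\ -d_j/4\le y-\gamma_{j-1}(x)<d_j/4\},
\]
and its sign is $z_I$. The set $A$ is the part of the strip where
$y<\gamma_K(x)$. The curves and cores all lie in $|y|\le H/7$.

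Since $\chi_I\ge1/2$ on $I^\circ$, each point of the core of $I$
satisfies $z_I(\gamma_j(x)-y)\ge d_j/4$. The graph of $\gamma_K$ and all
cores of later stages lie within vertical distance $\sum_{i>j}d_i<d_j/7$
of the graph of $\gamma_j$. So the core of $I$ avoids all later cores. It
lies below $\gamma_K$ if $z_I=+1$ and above it if $z_I=-1$. Distinct
cores of the same stage occupy different columns.

\emph{Repetition and translation.}
Place independent copies of this construction in all vertical translates
of the strip by multiples of $H$. Translate the whole picture by an
independent vector $(x_0,y_0)$ that is uniform on
$\{0,\dots,\ell_1-1\}\times[0,H)$. Then intersect all sets with $\Z^2$.
Let $\cG_j$ be generated by $(x_0,y_0)$ and the signs of stages at most
$j$. Properties (i) and (ii) follow from the construction.

A core of stage $j$ has $\ell_j/2$ columns, each with $d_j/2$ vertices,
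so $|T|=bNd_j^2$. To compute probabilities, condition on $x_0$ and use
the following fact. Suppose that each strip carries a set of heights,
and that these sets have a common law up to translation between strips.
Then a fixed height belongs to their union, shifted by $y_0$, with
probability equal to the expected length of one set divided by $H$.
A fixed column lies in a middle half of stage $j$ with probability $1/2$.
So a fixed vertex lies in a core of $\cT_j$ with probability
$\frac12\cdot\frac{d_j}{2H}=\theta_j$. This proves (iii).

\emph{Directional perimeters.}
Fix a vertex $v$ and a neighbor $v'$. The probability that $v\in A$ and
$v'\notin A$ is $1/H$ for a vertical neighbor. By~\eqref{eq:slope}, it is
at most $1/(2bH)$ for a horizontal neighbor.

Next consider the event that $v$ lies in some $T\in\cT_j$ and
$v'\notin T$. For a vertical neighbor, its probability is $1/(2H)$. For a
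horizontal neighbor, either $v$ lies in the end column of $T$ facing
$v'$, or its height lies in the difference of two consecutive vertical
sections of the core. The probability is therefore at most
\[
 \frac1{\ell_j}\cdot\frac{d_j}{2H}+\frac1{2bH}\le\frac1{bH}.
\]
In both cases, the sum over the four neighbors, weighted by $J_1$ or
$J_2$, is at most $(2J_1/b+J_2)/H$ or $(J_1/b+2J_2)/H$, and hence at most
$3J_2/H$.

An edge leaving $A\cap\Lambda$ leaves $A$ or leaves $\Lambda$, and its
inner endpoint lies in $\Lambda$. This gives the first bound in (iv).
The second follows in the same way, because the inner endpoint of an edge
leaving $\Lambda$ lies in a core of $\cT_j$ with probability $\theta_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
The density of mass moved from $x$ to $x+u$ is
$\frac12\min\{p(x),p(x+u)\}$. The same density is moved from $x+u$ to
$x$, so $p$ is preserved. Next,
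$1-\E r^\pm=\int\min\{p(x),p(x\pm u)\}\,dx$, and the two integrals agree
by translation.

For $w\ge0$ we have $(1-w)_+\le2|1-\sqrt w|$. Thus
\[
 \E(r^\pm)^2\le4\int\bigl(\sqrt{p(x\pm u)}-\sqrt{p(x)}\bigr)^2dx
 =8\Bigl(1-\int\sqrt{p(x\pm u)p(x)}\,dx\Bigr).
\]
The last integral factors over the coordinates. By (H3), the factor for
$(v,i)$ lies in $[0,1]$ and is at least $1-u_{v,i}^2/(8\eps^2)$. The
product is therefore at least $1-\norm u_2^2/(8\eps^2)$.
\end{proof}

\section{Proofs of Corollary~\ref{cor:pressure} and Theorem~\ref{thm:boundary}}
\label{app:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:pressure}]
Let $\omega(t)$ be the factor before the parentheses in~\eqref{eq:main}.
Letting $L\to\infty$ in that inequality gives
\[
 \psi(x+t)+\psi(x-t)-2\psi(x)\le t\,\omega(t)\qquad(x\in I,\ 0<t\le t_0).
\]
Since $\psi$ is convex and $\omega(t)\to0$ as $t\downarrow0$, $\psi$ is
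differentiable on $I$. For $a<a'$, take $t=a'-a$ and $x=(a+a')/2$.
Convexity gives $\psi(a)+\psi(a')\ge2\psi(x)$, and so
\[
 \psi'(a')-\psi'(a)\le
 \frac{\psi(x+t)-\psi(a')-\psi(a)+\psi(x-t)}{t/2}\le2\omega(t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
If $r_L\ge1$, take $R=2$. Otherwise put $s=t_0L^{-1/4}$. Since
$b\le\sqrt L$, we have $\cP(\Lambda)\le4J_2L^{3/2}$ and
$J\le J_2L^{1/4}$. By~\eqref{eq:param},
\begin{equation}\label{eq:small}
 \frac{\cP(\Lambda)}{sL^2}\le\frac{4J}{\eps}L^{-1/4},\qquad
 \frac J{sL}\le\frac J\eps L^{-1/2}.
\end{equation}
The first quantity is bounded by a universal constant, because $r_L<1$.
Theorem~\ref{thm:main} therefore gives $\Gamma_\Lambda(s)\le Cr_LL^2$.

By convexity, $\E\ip{m^0}\varphi_\Lambda$ lies in
$[\E Y_\Lambda^-(s),\E Y_\Lambda^+(s)]$. Lemmas~\ref{lem:restrict}(a)
and~\ref{lem:local} now give~\eqref{eq:boundary} with
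\[
 R=\frac{\Gamma_\Lambda(s)}{L^2}+R',\qquad
 R'=\frac{Z_\Lambda+2W_\Lambda/s}{L^2}.
\]
By~\eqref{eq:small}, $\norm{R'}_{L^2}\le12(J/\eps)L^{-1/4}$. Hence $R'$
exceeds $12(J/\eps)L^{-1/12}$ with probability at most $L^{-1/3}$. Both
bounds on $R$ follow, since $L^{-1/12}\le C(\log L)^{-3/4}$.

For~\eqref{eq:l1}, let $\varphi_{v,i}$ be the sign of
$\E m_{v,i}-\E m^0_{v,i}$, set the other coordinates of $\varphi$ to
zero, and take expectations in~\eqref{eq:boundary}.
\end{proof}

\section{Proofs of the sharpness results}\label{app:lower}

\subsection{Auxiliary lemma}

\begin{lemma}[Order below the rounding scale]\label{lem:peierls}
For $q\ge2$ and $0<\eta<1$ there are $c_0,\beta_0>0$, depending only on
$q$ and $\eta$, with the following property. Let $\Lambda$ be a square of
side $L\ge4$. In~\eqref{eq:potts}, replace $\eps$ at each $v\in\Lambda$
by a deterministic $a_v\in[0,a]$. If $a(\log L)^{3/4}\le c_0J$ and
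$\beta\in[\beta_0/J_2,\infty]$, then
$\E\mu^1_\Lambda(\sigma_v\ne1)\le\eta$ for every $v\in\Lambda$.
\end{lemma}

\subsection{Proofs of Theorem~\ref{thm:sharp} and Corollary~\ref{cor:potts}}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $c_0,\beta_0$ from Lemma~\ref{lem:peierls} with $q=2$ and
$\eta=1/4$. Use the interaction in~\eqref{eq:potts}, the fields
$h_{v,i}=\eps g_{v,i}$ for $i=1,2$, and the observables
\[
 f_{v,i}=\alpha_v\one\{\sigma_v=i\},\qquad
 \alpha_v=\min\Bigl\{1,\frac{c_0J}{\eps\{\log(e+\norm v_\infty)\}^{3/4}}\Bigr\}.
\]
Then (H1)--(H3) hold. On $\Lambda=\{L+1,\dots,2L\}^2$ we have
$\eps\alpha_v(\log L)^{3/4}\le c_0J$ and $\alpha_v\ge c\min\{1,r_L\}$.
The lemma and the symmetry between the two colors give
\[
 \E\langle f_{v,1}\rangle^1_\Lambda-\E\langle f_{v,1}\rangle^2_\Lambda
 \ge\alpha_v/2,
\]
where the superscripts are the boundary colors. Average over $v\in\Lambda$.
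\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
Hypotheses (H1)--(H3) hold with $n=q$, $h_{v,i}=\eps g_{v,i}$,
$f_{v,i}=\one\{\sigma_v=i\}$, and $W_A=\cP(A)$. Ground states are almost
surely unique, so color symmetry gives $\E m^0_{v,1}=1/q$ for every
$\beta\in(0,\infty]$. Thus~\eqref{eq:l1} gives $\mathfrak m(L)\le Cr_L$
for $L\ge L_0$, which proves the upper bound.

For the lower bound, apply Lemma~\ref{lem:peierls} with $a_v=\eps$ and
$\eta=(1-1/q-\delta)/2$. It gives $\mathfrak m(L)>\delta$ whenever
$L\ge4$ and $\log L\le(c_0J/\eps)^{4/3}$.
\end{proof}

\subsection{Proof of the auxiliary lemma}

We follow the method of Ding and Zhuang~\cite{DZ}, which permutes the
spins and the field together. We use Talagrand's comparison
inequality~\cite[Section~8.6]{Ver}: if a centered process $(X_w)$, indexed
by a finite subset of a Euclidean space, has sub-Gaussian increments
$\norm{X_w-X_{w'}}_{\psi_2}\le M\norm{w-w'}_2$, then
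$\E\max_wX_w\le CM\,\E\max_w\ip gw$ for a standard Gaussian vector $g$.

\begin{proof}[Proof of Lemma~\ref{lem:peierls}]
It suffices to treat $\beta<\infty$, since the case $\beta=\infty$ then
follows by dominated convergence. Let $F(g)$ be $\beta^{-1}$ times the
logarithm of the partition function with boundary color $1$. For
$A\subseteq\Lambda$ and $1\le k<q$, obtain $g^{A,k}$ from $g$ by shifting
the color labels cyclically by $k$ at each vertex of $A$. Put
$\Delta_{A,k}=F(g^{A,k})-F(g)$.

\medskip\noindent\emph{Step 1: Uniform control of the free-energy changes.}
Fix $k$ and omit it from the notation. Given the field outside the
symmetric difference $A\triangle B$, the arrays $g^A$ and $g^B$ have the
same law. So $\Delta_A-\Delta_B$ is conditionally centered. It is also
$2a\sqrt{|A\triangle B|}$-Lipschitz in the remaining coordinates.
Gaussian concentration gives
$\norm{\Delta_A-\Delta_B}_{\psi_2}\le Ca\sqrt{|A\triangle B|}$.

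For nonempty $A$, put $n_A=\sqrt{P_1(A)P_2(A)}$. We have
\[
 \frac{\Delta_A}{n_A}-\frac{\Delta_B}{n_B}
 =\frac{\Delta_A-\Delta_{A\cap B}}{n_A}
 -\frac{\Delta_B-\Delta_{A\cap B}}{n_B}
 +\Bigl(\frac1{n_A}-\frac1{n_B}\Bigr)\Delta_{A\cap B}.
\]
The sets $A\setminus B$, $B\setminus A$, and $A\cap B$ are disjoint.
Hence the left side has $\psi_2$ norm at most
$Ca\norm{\one_A/n_A-\one_B/n_B}_2$. Add the index $0$, with value $0$, to
this process. The comparison inequality and~\eqref{eq:D} give
\[
 \E\max_{A\ne\varnothing}(\Delta_A/n_A)_+\le Ca(\log L)^{3/4}\le Cc_0J.
\]
By Markov's inequality and a union bound over $k$, with probability at
least $1-Cq^2c_0$,
\begin{equation}\label{eq:good}
 \Delta_{A,k}\le\frac{Jn_A}{q-1}\le\frac{\cP(A)}{2(q-1)}
 \qquad\text{for all }A\ne\varnothing\text{ and all }k.
\end{equation}
The second inequality is the arithmetic--geometric mean inequality.
Choose $c_0$ so that $Cq^2c_0\le\eta/2$.

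\medskip\noindent\emph{Step 2: The contour sum.}
Suppose that $\sigma_v\ne1$. Let $S\subseteq\Lambda$ be the monochromatic
cluster of $v$. Let $A\subseteq\Lambda$ be the complement of the infinite
component of $\Z^2\setminus S$. Every edge leaving $A$ has its inner
endpoint in $S$, so its endpoints have different colors. Exactly one
nonzero cyclic shift of the colors in $A$ makes them equal. Therefore
some shift $k$ lowers the interaction energy by at least $\cP(A)/(q-1)$.

Shifting the field along with the spins leaves the field energy
unchanged. For fixed $(A,k)$, the map on spin configurations is injective.
Hence the configurations that lead to the pair $(A,k)$ have
$\mu^1_\Lambda$-probability at most
\[
 \exp\bigl(-\beta\cP(A)/(q-1)+\beta\Delta_{A,k}\bigr).
\]
Both $A$ and its complement are connected, so the boundary of $A$ is a
simple dual cycle around $v$. There are at most $\ell3^\ell$ such cycles
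of length $\ell$, and each has $\cP(A)\ge J_2\ell$. On the
event~\eqref{eq:good},
\[
 \mu^1_\Lambda(\sigma_v\ne1)\le(q-1)\sum_{\ell\ge4}\ell3^\ell
 \exp\Bigl(-\frac{\beta J_2\ell}{2(q-1)}\Bigr)\le\frac\eta2,
\]
provided that $\beta_0$ is large enough. Adding the probability
that~\eqref{eq:good} fails completes the proof.
\end{proof}

\end{document}
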